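\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,enumerate}
\usepackage{a4,parskip}
\usepackage{hyperref}

\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ord}{\mathop{\rm ord}\nolimits}
\newcommand{\ty}[1]{\mathbf{#1}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[Picard-maximal surfaces fill the geography up to slope 60/7]{Surfaces with maximal Picard number fill the geography up to slope 60/7}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14J29; 14C22, 14D06, 14H57}
\keywords{Surface of general type, Picard number, geography, hyperelliptic fibration, Belyi map}


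\begin{abstract}
We study the Chern numbers of complex surfaces of general type with maximal Picard number. For $\chi\geq 253$ we show that every value of $K^2$ between Noether's bound $2\chi-6$ and $\frac{60}7\chi-229$ occurs, and that it occurs on a simply connected surface if $K^2\leq\frac{22}3\chi-115$. In particular, all but finitely many admissible pairs of non-positive signature are realised. For every odd $d\geq5$ we obtain a surface with maximal Picard number which is homeomorphic to a smooth surface of degree $d$ in $\PP^3$.
\end{abstract}

\maketitle

\section{Introduction}

A smooth complex projective surface is called Picard-maximal if its Picard number $\rho$ equals the Hodge number $h^{1,1}$. It is a long-standing problem to decide which surfaces of general type can have this property \cite{Pe82}, \cite{Be}. For quintics in $\PP^3$, where $h^{1,1}=45$, the bound is attained if rational double points are allowed \cite{Sch}. Smooth quintics are known with $\rho=41$, by Rams and Sch\"utt \cite{RS}, and with $\rho=43$, by Yu and Zhu \cite{YZ}. Beyond individual examples, one would like to know which Chern numbers are compatible with maximal Picard number. Minimal surfaces of general type satisfy $2\chi-6\leq K^2\leq 9\chi$, where $\chi=\chi(\OO)$. As far as we know, the largest part of this region that has been filled with Picard-maximal surfaces is $K^2\leq\frac52\chi-11$, due to Bin and Lorenzo \cite{BL1}.

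We prove that for $\chi\geq253$ Picard-maximal surfaces exist in the whole range
\[
2\chi-6\;\leq\;K^2\;\leq\;\tfrac{60}7\chi-229,
\]
and that they can be chosen simply connected for $K^2\leq\frac{22}3\chi-115$ (Theorem \ref{thm}). Thus maximal Picard number imposes no condition on the Chern numbers of surfaces of non-positive signature, with at most finitely many exceptions. The Hodge numbers of smooth surfaces in $\PP^3$ are realised in every degree $d\geq5$, and so is their topological type in every odd degree (Corollary \ref{cor:P3}). We do not settle whether a smooth quintic can itself have Picard number $45$, and slopes $K^2/\chi$ above $60/7$ are not covered.

The main construction attaches a fibration of genus $4$ to a triangulated surface. It is set up in Section \ref{s:pencil}. Section \ref{s:lower} bounds the Picard number from below by counting fibre components, and Section \ref{s:upper} shows that this count equals $h^{1,1}$. In Section \ref{s:tri} we produce enough triangulations to cover the slopes between $3$ and $60/7$. Smaller slopes are reached with bidouble covers in Section \ref{s:bi}, and Section \ref{s:end} combines the two constructions.

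\section{A pencil of curves of genus four}
\label{s:pencil}

We work over $\C$. Consider the binary forms
\[
T=xz(x^4-z^4),\qquad f_\lambda=x^4+2\lambda x^2z^2+z^4 .
\]
For $\lambda\notin\{1,-1,\infty\}$ the equation
\begin{equation}\label{eq:pencil}
C_\lambda:\quad w^2=T\cdot f_\lambda
\end{equation}
defines a smooth curve of genus $4$. The zeros of $T$ are the vertices of an octahedron. Its rotation group $G\cong\Sym_4$ permutes the divisors $\{f_\lambda=0\}$. The subgroup $V=\{x\mapsto\pm x^{\pm1}\}$ fixes each of them, and $G/V\cong\Sym_3$ acts on the $\lambda$-line as the permutation group of $\{1,-1,\infty\}$.

By a \emph{triangulation} we mean a closed connected oriented surface $B$ glued from finitely many triangles by pairing their sides. Loops, multiple edges and self-folded triangles are allowed. The degree $n_P$ of a vertex $P$ is the number of corners at $P$. Taking the triangles equilateral makes $B$ a compact Riemann surface. Euler's formula gives its genus $b$:
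\begin{equation}\label{eq:euler}
b-1=\sum_P\frac{n_P-6}{12}.
\end{equation}

Colour the three corners of one triangle with $1,-1,\infty$. There is a unique conformal map of the triangle onto the upper or lower half plane which sends each corner to its colour. By Schwarz reflection it continues to a multivalued function
\[
\lambda:\;B^\circ=B\setminus\{\text{vertices}\}\longrightarrow\PP^1\setminus\{1,-1,\infty\}.
\]
On crossing an edge, the two ends of the edge keep their colours. We denote the monodromy of $\lambda$, or equivalently of the colouring, by $\bar\varphi:\pi_1(B^\circ)\to\Sym_3$. Near a vertex of degree $n$ we can pass to a branch for which the vertex has colour $\infty$. Then
\begin{equation}\label{eq:local}
2\lambda=t^{-n/2}
\end{equation}
for a suitable local parameter $t$.

We only use triangulations with all degrees in $\{1,2,4,6,8\}$. Each vertex is assigned one of the \emph{types} in Table \ref{tab:forms}, and the number in the name of the type is the degree of the vertex. So there is a choice at the vertices of degree $1$ and $2$. The element of $G$ in the table lifts the local monodromy of the branch \eqref{eq:local}. The last column lists binary forms of degree $10$, written with $z=1$.

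\begin{table}[ht!]
\[
\begin{array}{c|c|l}
\text{type}&\text{element of }G& F_P\\
\hline
\ty2,\ty4,\ty6,\ty8 & x\mapsto x & x(x^4-1)(t^ex^4+x^2+t^e),\quad e=n_P/2\\
\ty2' & x\mapsto -x & x(x^4-t^2)(x^4+x^2+t^2)\\
\ty1 & x\mapsto\pm ix & x(x^4-t)(x^4+x^2+t)\\
\ty1' & x\mapsto i/x & (x^2-t)(x^4+6tx^2+t^2)\big((x^2-t)^2+tx(x^2+t)\big)
\end{array}
\]
\caption{Types of vertices}
\label{tab:forms}
\end{table}

A triangulation with such an assignment is called \emph{good} if
\begin{enumerate}[(i)]
\item $\bar\varphi$ is surjective,
\item some vertex has type $\ty1'$,
\item there is a triangle each of whose vertices has type $\ty2$, $\ty4$ or $\ty6$.
\end{enumerate}
We fix a good triangulation until the end of Section \ref{s:upper}. The first two conditions remove all global obstructions to prescribing the local equations.

\begin{Lemma}\label{lem:lift}
There is a lift $\varphi:\pi_1(B^\circ)\to G$ of $\bar\varphi$ whose local monodromy at each vertex, for a suitable branch \eqref{eq:local}, is the element in Table \ref{tab:forms}.
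\end{Lemma}

\begin{proof}
Since $G=V\rtimes\Sym_3$, lifts exist. Up to conjugation by $V$ they form a torsor under $H^1(B^\circ,V)$, where $V$ is a local system through $\bar\varphi$. The same holds over a small punctured disc $U_P$ around each vertex. In the exact sequence
\[
H^1(B^\circ,V)\longrightarrow\bigoplus_PH^1(U_P,V)\longrightarrow H^2_c(B^\circ,V)
\]
the last group is the group of coinvariants of $V$ under $\pi_1(B^\circ)$. It vanishes by (i). Hence the local lifts can be prescribed at will.
\end{proof}

\begin{Lemma}\label{lem:model}
There are a $\PP^1$-bundle $Y\to B$ and a double cover $X'\to Y$ with the following properties. Locally over $B^\circ$, the surface $X'$ is the family \eqref{eq:pencil}. Near a vertex $P$ it is given by $w^2=F_P$.
\end{Lemma}

\begin{proof}
Let $B'\to B^\circ$ be the finite unramified Galois cover defined by $\ker\varphi$. The function $\lambda$ is single-valued on $B'$, and the divisor $\{Tf_\lambda=0\}\subset B'\times\PP^1$ is invariant under the diagonal action of the Galois group. The quotient is a $\PP^1$-bundle over $B^\circ$ with a divisor which is \'etale of degree $10$ over $B^\circ$. By Tsen's theorem, the generic fibre of this divisor is defined by a binary form $F$ over $\C(B)$.

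Near a vertex, any M\"obius transform of $x$ which is invariant under the local monodromy is a fibre coordinate on the quotient. For the four rows of Table \ref{tab:forms} we take
\[
x,\qquad t^{1/2}x,\qquad t^{1/4}x,\qquad t^{1/2}\,\frac{x-\zeta}{x+\zeta}\quad(\zeta=e^{\pi i/4}).
\]
Substituting into $Tf_\lambda$ and using \eqref{eq:local} gives a scalar multiple of $F_P$. In the last case the term $tx(x^2+t)$ first appears with coefficient $8i$, which is removed by a rescaling $(x,t)\mapsto(cx,c^2t)$.

At a point $P\in B^\circ$, let $F_P$ be a local equation of the divisor; its discriminant is a unit. For every $P\in B$ we then have
\[
F=c_P\cdot F_P\circ A_P,\qquad c_P\in\C((t))^*,\quad A_P\in\mathrm{GL}_2\big(\C((t))\big),
\]
and we can take $c_P=1$, $A_P=1$ for almost all $P$. Let $P_0$ be a vertex of type $\ty1'$. Since $\mathrm{Pic}^0(B)$ is divisible, we can multiply $F$ by a rational function on $B$ so that $\ord_P c_P$ is even for all $P\neq P_0$. The identity
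\[
x^{10}F_{P_0}(t/x)=-t^5F_{P_0}(x)
\]
shows that the parity of $\ord_{P_0}c_{P_0}$ can be reversed by changing $A_{P_0}$. So all $c_P$ may be assumed to be squares.

The matrices $A_P$ now define a vector bundle $W$ of rank $2$ on $B$, and the square roots of the $c_P$ define a line bundle $M$, such that $F$ becomes a section of $\mathrm{Sym}^{10}W\otimes M^{2}$ with local equations $F_P$. We take $Y=\PP(W)$ and the double cover defined by this section.
\end{proof}

Let $X\to B$ be the relatively minimal smooth model of $X'\to B$. Sections \ref{s:lower} and \ref{s:upper} will show that $X$ is Picard-maximal and that its Chern numbers are sums of contributions from the vertices. This is the main step towards the following result.

\begin{Theorem}\label{thm}
Let $\chi$ and $K^2$ be integers with $\chi\geq253$ and
\[
2\chi-6\;\leq\;K^2\;\leq\;\tfrac{60}{7}\chi-229 .
\]
Then there is a minimal surface of general type with these invariants and with $\rho=h^{1,1}$. If $K^2\leq\frac{22}3\chi-115$, then it can be chosen simply connected.
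\end{Theorem}

In particular, every pair with $2\chi-6\leq K^2\leq 8\chi$ and $\chi\geq401$ is realised. Every rational number in $[2,\frac{60}7)$ is the slope of a Picard-maximal surface, and every rational number in $[2,\frac{22}3)$ is the slope of a simply connected one.

\begin{Remark}
Persson \cite{Pe82} constructed Picard-maximal surfaces on the line $K^2=2\chi-6$ for $\chi\not\equiv0\bmod 6$, and a sequence of double planes with slopes tending to $4$. Bin and Lorenzo covered all pairs with $K^2\leq\frac52\chi-11$ by bidouble covers \cite{BL1}, and found further sequences with limit slope $4$ \cite{BL2}. Section \ref{s:bi} follows their method. Examples of larger slope, such as certain products of curves, are collected in \cite{Be}.
\end{Remark}

\begin{Remark}
The idea of accounting for all of $h^{1,1}$ by fibre components in a modular family goes back to Shioda's elliptic modular surfaces \cite{Sh}. Arapura and Solapurkar carried it over to fibrations of genus $2$ and $3$ \cite{AS}, \cite{So}. The curves \eqref{eq:pencil} carry an action of the quaternion group, see \cite{CLV}, and are known to form a Shimura family \cite{FGP}. Lu and Zuo \cite[Example~8.2]{LZ} exhibit a Shimura family of hyperelliptic curves of genus $4$ with six singular fibres, containing twelve elliptic curves in all. These are the numerical data of a triangulation with six vertices of type $\ty8$, so the slope $60/7$ is implicit in their example. What we add is the use of non-semistable and twisted fibres, which can be combined freely enough to reach all Chern numbers in Theorem \ref{thm} and to make the surfaces simply connected. Our proofs use no results on Shimura curves.
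\end{Remark}

\section{Lower bound -- singular fibres}
\label{s:lower}

We pass from $X'$ to $X$ by the canonical resolution \cite[III.7, V.22]{BHPV}, followed by the contraction of $(-1)$-curves in fibres. Recall that blowing up a point of multiplicity $2k$ or $2k+1$ of the branch curve lowers $\chi$ by $\binom k2$ and $K^2$ by $2(k-1)^2$. Simple singularities of the branch curve change neither invariant, and they give rational double points of the same type on the cover.

For a vertex $P$, let $\delta_P$ be the order of the discriminant of $F_P$. Let $\varepsilon_P$ be the number of $(-1)$-curves to be contracted over $P$, and let $r_P+1$ be the number of components of the fibre of $X$ over $P$.

\begin{Lemma}\label{lem:fibres}
The numbers $\delta_P,\varepsilon_P,r_P$, and the multiplicities greater than $3$ met in the canonical resolution over $P$, are as in Table \ref{tab:inv}. Every fibre of $X\to B$ has a component of multiplicity one.
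\end{Lemma}

\begin{table}[ht!]
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|c|c||c|c}
\text{type}&\delta_P&\text{multiplicities}&\varepsilon_P&r_P&\chi_P&K_P\\
\hline
\ty2&6&-&0&2&-1/3&-6\\
\ty4&12&-&0&8&5/6&0\\
\ty6&18&-&0&14&2&6\\
\ty8&24&4,\,4&2&2&7/6&10\\
\ty2'&24&5&0&8&2/3&-2\\
\ty1&12&-&0&6&1/12&-6\\
\ty1'&48&5,\,6&1&3&1/12&-3
\end{array}
\]
\caption{Local invariants (for the last two columns see \eqref{eq:contr})}
\label{tab:inv}
\end{table}

\begin{proof}
We compute $\delta_P$ as the sum of the orders of the differences of the roots of $F_P$, taken over ordered pairs.

\emph{Types $\ty2,\ty4,\ty6,\ty8$.} The branch curve has two singular points, at $x=0$ and at $x=\infty$, each equivalent to $x(x^2+t^e)=0$. Each contributes $6\cdot\frac e2$ to $\delta_P$. The fibre $t=0$ lifts to a reduced curve of geometric genus $2$. For $e=1,2,3$ the singularities are of type $A_1,D_4,E_7$, which gives $r_P=2,8,14$.

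For $e=4$, each of them is a triple point. After one blow-up the exceptional curve belongs to the branch curve, which then has an ordinary quadruple point. A second blow-up resolves it. The first exceptional curve lifts to a $(-1)$-curve and the second to an elliptic curve. After the two contractions, the fibre consists of the curve of genus $2$ and two elliptic curves.

\emph{Type $\ty2'$.} Seven roots tend to $0$. Three of them have order at least $1$ and four have order $\frac12$, with distinct leading terms. Hence $\delta_P=6+\frac{36}2=24$. The only singular point has the shape $x(x^2-t)(x^2+t)(x^2+t^2)=0$, of multiplicity $5$. After blowing it up, the branch curve contains the exceptional curve $E$. Its singularities are three nodes and one point of type $D_4$, all on $E$. So the fibre consists of the reduced elliptic curve over $t=0$, a $(-3)$-curve over $E$, and seven $(-2)$-curves.

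\emph{Type $\ty1$.} Here three roots have order at least $\frac12$ and four have order $\frac14$, so $\delta_P=\frac62+\frac{36}4=12$. The only singular point has the shape $x(x^4-t)(x^2+t)=0$ and is of type $D_6$. The remaining component of the fibre is a reduced elliptic curve.

\emph{Type $\ty1'$.} All ten roots have order $\frac12$. Each of the leading terms $\pm t^{1/2}$ is shared by three roots, whose differences have order $\frac34$. The other four leading terms are distinct. Hence $\delta_P=12\cdot\frac34+\frac{78}2=48$.

The origin has multiplicity $5$. Blowing up with $t=xt_1$ gives the branch curve
\[
x\,(x-t_1)(x^2+6xt_1+t_1^2)\big((x-t_1)^2+xt_1(x+t_1)\big)=0,
\]
where $E_1=\{x=0\}$ is the exceptional curve. Its only singular point is $x=t_1=0$, of multiplicity $6$. Blowing up with $t_1=xt_2$ gives
\[
(1-t_2)(1+6t_2+t_2^2)\big((1-t_2)^2+xt_2(1+t_2)\big)=0,
\]
together with $E_1$, which meets the new exceptional curve $E_2=\{x=0\}$ at $t_2=\infty$. The only singularity left is a node at $x=0$, $t_2=1$.

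The strict transform $\{t_2=0\}$ of the fibre misses the branch curve, so it lifts to two $(-2)$-curves of multiplicity one. The curve $E_2$ lifts to an elliptic curve, the node gives a $(-2)$-curve, and $E_1$ lifts to a $(-1)$-curve meeting only the elliptic curve. Contracting it leaves four components.
\end{proof}

The classes of an ample divisor, a fibre, and all but one component of each singular fibre are linearly independent. Therefore
\begin{equation}\label{eq:lower}
\rho(X)\;\geq\;2+\sum_Pr_P .
\end{equation}

\section{Upper bound -- the Hodge number}
\label{s:upper}

Let $k$ run through the numbers $\lfloor\mu/2\rfloor$ for the multiplicities $\mu$ listed at $P$ in Table \ref{tab:inv}. We put
\begin{equation}\label{eq:contr}
\chi_P=\frac{\delta_P}9-\sum_k\binom k2+\frac{n_P-6}4,\qquad
K_P=\frac{\delta_P}3-2\sum_k(k-1)^2+\varepsilon_P+2(n_P-6).
\end{equation}
The values are given in the table.

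\begin{Proposition}\label{prop:max}
The surface $X$ attached to a good triangulation is Picard-maximal. It satisfies
\[
\chi(\OO_X)=\sum_P\chi_P,\qquad K_X^2=\sum_PK_P,\qquad\pi_1(X)\cong\pi_1(B).
\]
If $\chi(\OO_X)\geq26$ and $K_X^2>0$, then $X$ is minimal of general type.
\end{Proposition}

\subsection{Chern numbers}
Write $\beta=b-1$ and $N=5\deg W+2\deg M$. The discriminant of $F$ is a section of $(\det W)^{90}\otimes M^{36}$, so
\[
18N=\sum_P\delta_P .
\]
The branch curve has class $2L$ with $L=\OO_Y(5)\otimes M$. We have $L^2=5N$, $L.K_Y=10\beta-N$, $K_Y^2=-8\beta$ and $\chi(\OO_Y)=-\beta$. Thus the invariants of $X'$ are
\[
2\chi(\OO_Y)+\tfrac12L.(L+K_Y)=2N+3\beta,\qquad 2(K_Y+L)^2=6N+24\beta .
\]
Now insert \eqref{eq:euler} and account for the blow-ups and contractions in Lemma \ref{lem:fibres}. This gives the formulas for $\chi(\OO_X)$ and $K_X^2$.

\subsection{Fundamental group}
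For a fibration without multiple fibres and with general fibre $C$, the sequence
\begin{equation}\label{eq:pi}
\pi_1(C)\longrightarrow\pi_1(X)\longrightarrow\pi_1(B)\longrightarrow1
\end{equation}
is exact \cite{Xi}. By Lemma \ref{lem:fibres} this applies to $X$. It remains to prove the following.

\begin{Lemma}\label{lem:pi}
The first map in \eqref{eq:pi} is trivial.
\end{Lemma}

\begin{proof}
Take a triangle as in (iii), and a branch of $\lambda$ which maps it onto the upper half plane. Let $C$ be the fibre at its centre $\lambda=i\sqrt3$. There the zeros of $f_\lambda$ are the vertices of a regular tetrahedron on the Riemann sphere, and the zeros of $T$ are the midpoints of its six edges. Each of the twelve half-edges joins two branch points, so its preimage in $C$ is a circle.

Choose nine half-edges forming a tree through all ten branch points. The complement of the tree is a disc without branch points. Hence the preimage of the tree generates $\pi_1(C)$. This preimage is obtained from the nine circles by successive one-point unions. So it suffices to show that all twelve circles are null-homotopic in $X$.

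Move along $\lambda=is$, with $s$ going from $\sqrt3$ to $\infty$. The zeros of $f_\lambda$ are $\pm\zeta r$ and $\pm\zeta^{-1}r^{-1}$, where $r^2=\sqrt{s^2+1}-s$. The two half-edges $[0,\pm\zeta r]$ shrink to $x=0$ without meeting other branch points. In the same way the two half-edges at $x=\infty$ shrink to $\infty$. The path ends at a vertex of type $\ty2$, $\ty4$ or $\ty6$, where $X'$ has rational double points over $x=0$ and $x=\infty$. So the four circles can be moved into arbitrarily small neighbourhoods of these points. The resolutions of such neighbourhoods are simply connected, and the four circles are null-homotopic.

An element of order $3$ in $G$ preserves the tetrahedron and permutes its three pairs of opposite edges cyclically. It acts on the upper half plane as a rotation about $i\sqrt3$. Thus the other two vertices of the triangle take care of the remaining eight circles.
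\end{proof}

\subsection{Proof of Proposition \ref{prop:max}}
By Lemma \ref{lem:pi} we have $\pi_1(X)\cong\pi_1(B)$, and so $q(X)=b$. Noether's formula and \eqref{eq:euler} give
\[
h^{1,1}(X)=10\chi(\OO_X)-K_X^2+2q(X)=2+\sum_P\Big(10\chi_P-K_P+\frac{n_P-6}6\Big).
\]
In each of the seven rows of Table \ref{tab:inv}, the term in brackets equals $r_P$. Comparing with \eqref{eq:lower}, we find $\rho(X)=h^{1,1}(X)$.

Suppose that $\chi(\OO_X)\geq26$ and that $E\subset X$ is a $(-1)$-curve. It does not lie in a fibre, so $b=0$ and $p_g(X)\geq25$. Each fibre $C$ imposes at most four conditions on $|K_X|$. Hence $K_X\sim6C+Z$ with $Z$ effective. Since $Z.C=6$, the multiplicity of $E$ in $Z$ is at most $6$. Then $K_X.E\geq6\,C.E-6\geq0$, a contradiction. So $X$ is minimal. Having $\chi>1$ and $K^2>0$, it is of general type.
\qed

\section{Slopes from $3$ to $60/7$ -- triangulations}
\label{s:tri}

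\begin{Lemma}\label{lem:tri}
Let $a\geq2$, $p\geq2$ and $h\geq0$ be integers. There is a triangulation of genus $h$ with the following numbers of vertices:
\[
\begin{array}{c|c|c|c|c|c}
\text{degree}&1&2&4&6&8\\
\hline
\text{number}&2p&2&2&a&5p+6h
\end{array}
\]
Its monodromy $\bar\varphi$ is surjective, and it has a triangle with vertices of degrees $4,6,6$.
\end{Lemma}

\begin{proof}
Consider the sequence
\[
(\ell_1,\dots,\ell_s)=(1,\underbrace{1,\dots,1}_{a},\underbrace{1,\dots,1}_{6h},\underbrace{2,1,2,\;\dots,\;2,1,2}_{p\text{ blocks}},1).
\]
We build a triangulated polygon along a zigzag path $c_0,c_1,\dots,c_{s+1}$. If $\ell_j=1$, we fill the angle at $c_j$ with the triangle $c_{j-1}c_jc_{j+1}$. If $\ell_j=2$, we fill it with two triangles $c_{j-1}c_ju_j$ and $u_jc_jc_{j+1}$, where $u_j$ is a new vertex. Now glue two copies of the polygon along their boundaries. We obtain a sphere on which $c_0$ and $c_{s+1}$ have degree $2$, the vertices $c_1$, $c_s$ and all $u_j$ have degree $4$, and $c_j$ has degree $2\ell_j+4$ for $1<j<s$. Its vertices admit a colouring by three colours in which each triangle shows all three.

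\emph{Vertices of degree one.} Let $j$ be the middle index of a block $2,1,2$. Then $c_j$ has degree $6$ and is joined to $u_{j-1}$ and to $u_{j+1}$. For $u=u_{j\pm1}$, slit the sphere along the edge $uc_j$ and insert a disc made of two triangles. The first has as its sides the two banks of the slit and a loop at $u$. The second is self-folded, fills the loop, and has a new vertex of degree $1$ in its interior. This raises the degree of $u$ by $4$ and that of $c_j$ by $1$. After both insertions, the five vertices $c_j,c_{j\pm1},u_{j\pm1}$ have degree $8$. We do this in each block.

\emph{Handles.} Split the $6h$ vertices of the third group into runs $c_j,\dots,c_{j+5}$. For each run, remove the disjoint triangles $c_jc_{j+1}c_{j+2}$ and $c_{j+3}c_{j+4}c_{j+5}$ from one copy of the polygon. Join the two holes, respecting orientations, by an annulus made of the six lateral faces of a triangular antiprism. Each of the six vertices loses one corner and gains three, so its degree becomes $8$. The genus rises by $1$.

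This gives the stated numbers of vertices. The triangle $c_1c_2c_3$ has degrees $4,6,6$.

On the complement of the slits and the holes, which is connected, the original colouring defines a single-valued branch of $\lambda$. Continuing it into one of the inserted discs at $c_j$ gives the vertex of degree $1$ the colour of $c_j$. The monodromy around that vertex is therefore the transposition fixing the colour of $c_j$. Let $c_j$ and $c_{j+3}$ be the middle vertices of consecutive blocks. As $\ell_{j+2}=2$, the vertex $c_{j+3}$ has the colour of $c_{j+1}$, which differs from that of $c_j$. So the image of $\bar\varphi$ contains two distinct transpositions.
\end{proof}

We give type $\ty1'$ to $\sigma$ of the vertices of degree $1$, and type $\ty2'$ to $\tau$ of the vertices of degree $2$, where
\[
1\leq\sigma\leq2p,\qquad0\leq\tau\leq2 .
\]
The triangulation is then good. By Proposition \ref{prop:max} and Table \ref{tab:inv}, we obtain a Picard-maximal surface with
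\begin{equation}\label{eq:chern}
\begin{aligned}
\chi&=1+2a+6p+\tau+7h,\\
K^2&=-12+6a+38p+3\sigma+4\tau+60h .
\end{aligned}
\end{equation}
It is simply connected if $h=0$.

\begin{Proposition}\label{prop:high}
A minimal Picard-maximal surface of general type with invariants $\chi,K^2$ exists in each of the following cases:
\begin{enumerate}[\rm(a)]
\item $3\chi+246\leq K^2\leq\frac{22}3\chi-115$;
\item $\frac{22}3\chi-115<K^2\leq\frac{60}7\chi-229$.
\end{enumerate}
In case {\rm(a)} it can be chosen simply connected.
\end{Proposition}

\begin{proof}
(a) We solve \eqref{eq:chern} with $h=0$. Choose $\tau\in\{0,1\}$ with $\chi-1-\tau$ even, and put
\[
m=K^2-3\chi+15-\tau\;\geq\;260 .
\]
The equations become
\[
m=20p+3\sigma,\qquad 2a=\chi-1-\tau-6p .
\]
Let $p$ be the least integer with $26p\geq m$ and $26p\equiv m\bmod3$. Then $p\geq10$ and $26p\leq m+75$. The number $\sigma=(m-20p)/3$ is an integer, and $\sigma\leq2p$. It is positive because $20p\leq\frac{10}{13}(m+75)<m$. Finally, the inequality $3K^2\leq22\chi-345$ gives
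\[
78p\;\leq\;3(m+75)\;\leq\;13\chi-75-3\tau\;\leq\;13(\chi-5-\tau),
\]
so $a\geq2$. The hypothesis forces $\chi\geq84$ and $K^2>0$, so the surface is minimal of general type.

(b) Put $D=22\chi-3K^2$ and $\Delta=60\chi-7K^2$, so that $D<345$ and $\Delta\geq1603$. Replacing $(\chi,K^2)$ by $(\chi-7,K^2-60)$ leaves $\Delta$ unchanged and raises $D$ by $26$. After a suitable number $h$ of such steps we have $345\leq D\leq370$. At that point
\[
K^2-3\chi=\tfrac12(\Delta-3D)\;\geq\;246,
\]
so the new pair satisfies (a). We use the parameters $a,p,\sigma,\tau$ found for it, together with this value of $h$, in \eqref{eq:chern}.
\end{proof}

\section{Slopes from $2$ to $4$ -- bidouble covers}
\label{s:bi}

\begin{Proposition}\label{prop:low}
Let $K^2>0$ and $2\chi-6\leq K^2\leq4\chi-8$. Then there is a simply connected minimal Picard-maximal surface of general type with these invariants.
\end{Proposition}

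\subsection{The covers}
Put $\kappa=K^2-2\chi+6\geq0$ and $m_0=\chi-\lceil\kappa/2\rceil$. The hypothesis gives $m_0\geq1$. Let $Q=\PP^1\times\PP^1$, with coordinates $(x,t)$. We write $F_s=\{t=s\}$, and $\Sigma$ and $F$ for the classes of $\{x=\text{const}\}$ and $F_s$. Consider the divisors
\begin{align*}
D_1&=\{x=t^k\},\\
D_2&=\{x=c\}+\Phi_2,\\
D_3&=\{x=0\}+\{x=\infty\}+\{xt^m=1\}+\Phi_3,
\end{align*}
with the data in Table \ref{tab:bi}. There $s$ denotes a solution of $2s^m=1$. The last column lists the points which lie on all three $D_i$; let $\nu$ be their number. In the last row $\chi\geq4$, so $m\geq1$ in all cases.

\begin{table}[ht!]
\[
\begin{array}{l|l||c|c|c|c|c|c}
\kappa&m_0&k&m&c&\Phi_2&\Phi_3&D_1\cap D_2\cap D_3\\
\hline
\text{even}&\text{odd}&\kappa&m_0&2&0&F_0&\emptyset\\
\text{even},\ \geq2&\text{even}&\kappa-1&m_0&2&F_s&F_0&\emptyset\\
\text{odd}&\text{even}&\kappa&m_0&2&F_\infty&F_0&(\infty,\infty)\\
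\text{odd},\ \geq3&\text{odd}&\kappa-1&m_0&2&F_s+F_\infty&F_0&(\infty,\infty)\\
1&\text{odd}&2&m_0&1&0&F_0&(1,1)\\
0&\text{even}&2&m_0-2&1&0&F_0+F_\infty&(1,\pm1)
\end{array}
\]
\caption{Branch data}
\label{tab:bi}
\end{table}

Let $f_i$ be the number of fibres in $\Phi_i$. In each row the numbers
\[
e_1=\tfrac12(k+m+f_3),\qquad e_2=\tfrac12(m+f_2+f_3)
\]
are integers. So $D_i+D_3\sim2(2\Sigma+e_iF)$ for $i=1,2$, and the $D_i$ define a $(\Z/2\Z)^2$-cover of $Q$ \cite{Ca}.

At the $\nu$ common points all three $D_i$ are smooth, and $D_2$ is transverse to the other two. We blow up these points, with exceptional curves $E_j$, and replace each $D_i$ by its strict transform. No point then lies on all three divisors. Let $S'$ be the resulting cover.

Over a point of $D_i\cap D_j$, the surface $S'$ is given by $z_i^2=g_i$, $z_j^2=g_j$, where $g_i,g_j$ are local equations. Apart from normal crossings and simple singularities of a single $D_i$, the following configurations occur in suitable local coordinates $(\xi,\eta)$:
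\[
\begin{array}{c|c|c}
g_i&g_j&\text{singularity of }S'\\
\hline
\xi-\eta^l&\xi&A_{l-1}\\
\xi-\eta^l&\xi\eta&D_{l+2}\quad(D_3=A_3)\\
\eta&\xi(\xi-\eta^l)&A_{4l-1}
\end{array}
\]
Hence $S'$ has only rational double points. Let $S$ be its minimal resolution.

\subsection{Proof of Proposition \ref{prop:low}}
Put $n=k+m+f_2+f_3-4$. By the formulas for bidouble covers in \cite[\S2]{Ca}, the class $2K_S$ is the pull-back of $H=\Sigma+nF-\sum E_j$, and
\[
K_S^2=2n-\nu,\qquad\chi(\OO_S)=e_1+e_2-1 .
\]
Equivalently,
\[
K_S^2-2\chi(\OO_S)+6=k+f_2-\nu,\qquad\chi(\OO_S)=\tfrac12(k+f_2)+m+f_3-1 .
\]
In each row of Table \ref{tab:bi} these are the required invariants.

Since $2n-\nu>0$ and $\nu\leq2$, we have $n\geq\nu$. The blown-up points lie in distinct fibres. Thus $H$ is the sum of a general member of $|\Sigma|$, of $n-\nu$ general fibres, and of the strict transforms of those $\nu$ fibres. It meets each of these curves non-negatively, so it is nef. Hence $S$ is minimal of general type.

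The projection to $t$ is a fibration of genus $2$ on $S$, and such a fibration has no multiple fibres. As $F_0\subset D_3$, the preimage of $F_0$ in $S'$ is homeomorphic to the double cover of $F_0$ branched at the two points of $F_0\cap(D_1+D_2)$. This is a sphere. Resolving rational double points keeps the fibre simply connected. The first map in \eqref{eq:pi} factors through the fundamental group of this fibre, so $S$ is simply connected.

It remains to prove that $S$ is Picard-maximal. The transcendental part of $H^2(S,\Q)$ is the sum of the transcendental parts of the three intermediate double covers. The one branched along $D_1+D_2$ is ruled and contributes nothing. The other two are birational to elliptic surfaces $S_1,S_2$ with section over the $t$-line. Their branch curves $D_i+D_3$ have only simple singularities, so $\chi(\OO_{S_i})=e_i$.

The cross ratio of the four horizontal branch components is $t^{k+m}$ for $S_1$ and $ct^m$ for $S_2$. So $S_1$ has $k+m+2$ singular fibres and $S_2$ has $m+2$, at the points where the cross ratio is $0$, $1$ or $\infty$. All vertical branch components lie over such points. The singular fibres are therefore of type $I_l$ or $I_l^*$ with $l\geq1$, and the number of starred fibres is $f_3$ for $S_1$ and $f_2+f_3$ for $S_2$. In both cases, the number of singular fibres plus the number of starred ones equals $2e_i+2$. Counting fibre components gives
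\[
\rho(S_i)\;\geq\;2+12e_i-(2e_i+2)=10e_i=h^{1,1}(S_i).
\]
Thus the transcendental part of $H^2(S,\Q)$ has no component of type $(1,1)$, and $\rho(S)=h^{1,1}(S)$.
\qed

\section{The main theorem and surfaces in $\PP^3$}
\label{s:end}

\subsection{Proof of Theorem \ref{thm}}
For $\chi\geq253$ we have $4\chi-7\geq3\chi+246$. So Propositions \ref{prop:low} and \ref{prop:high}(a) together cover all $K^2$ from $2\chi-6$ to $\frac{22}3\chi-115$ by simply connected surfaces. Proposition \ref{prop:high}(b) covers the rest.
\qed

\subsection{Surfaces in $\PP^3$ up to homeomorphism}
We return to the question from the introduction. Picard-maximal surfaces in $\PP^3$ with at most rational double points are known in degrees $d\leq6$ \cite{Be}, \cite{Sch}. The following shows that the Hodge numbers are no obstruction in any degree, nor is the topological type in any odd degree.

\begin{Corollary}\label{cor:P3}
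For every $d\geq5$ there is a simply connected minimal Picard-maximal surface of general type with the Hodge numbers of a smooth surface of degree $d$ in $\PP^3$. If $d$ is odd, the two surfaces are homeomorphic.
\end{Corollary}

\begin{proof}
We have to realise $\chi=1+\binom{d-1}3$ and $K^2=d(d-4)^2$. For $d=5,6,7,8$ the pairs $(\chi,K^2)$ are $(5,5)$, $(11,24)$, $(21,63)$, $(36,128)$, and Proposition \ref{prop:low} applies. For $d=9,10,11$ we use \eqref{eq:chern} with $h=0$ and the following parameters:
\[
\begin{array}{c|c|c}
d&(\chi,K^2)&(a,p,\sigma,\tau)\\
\hline
9&(57,225)&(19,3,3,0)\\
10&(85,360)&(26,5,6,2)\\
11&(121,539)&(32,9,3,2)
\end{array}
\]
For $d\geq12$ we have $\chi\geq166$ and
\[
K^2-3\chi=\tfrac12d(d-3)(d-7)\geq270,\qquad K^2\leq6\chi\leq\tfrac{22}3\chi-115,
\]
so Proposition \ref{prop:high}(a) applies.

If $d$ is odd, then $K^2$ is odd, and both intersection forms are odd. They are indefinite and unimodular of the same rank and signature, hence isomorphic. By Freedman's theorem \cite{Fr}, two closed smooth simply connected $4$-manifolds with isomorphic intersection forms are homeomorphic.
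\end{proof}

\begin{Remark}
The corollary makes no claim about deformation types. For $d\geq7$ we do not know whether the deformation class of a smooth surface of degree $d$ contains a Picard-maximal member.
\end{Remark}

\end{document}
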